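\documentclass{article}
\usepackage{amssymb,amsmath,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Cb}{\mathrm{Cb}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\acl}{\mathrm{acl}}
\newenvironment{pf}{\par\noindent\emph{Proof:} }{\hfill$\square$\par\medskip}

\title{Field construction in non-distal dp-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Zilber's trichotomy for dp-minimal tame topological structures which are nowhere distal: if such a structure is not linear, its Shelah expansion interprets an infinite field. This follows from a theorem with no topology in it. In any NIP theory, a generically stable type of dp-rank one which carries a plane is either stable or gives rise to an infinite field. No $C$-relation, exchange property or completeness is assumed.
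\end{abstract}

\section{Introduction}

Zilber predicted that the geometry of a sufficiently minimal structure should be trivial, come from a module, or come from a field \cite{Z}. Hrushovski's strongly minimal sets refute this \cite{H}, and Baldwin used the same method to build a projective plane which interprets no infinite group \cite{B}. The prediction becomes true in the presence of a good topology, as in Zariski geometries \cite{HZ} and o-minimal structures \cite{PS}. It also holds for various reducts of fields, see \cite{CHY}, but there a field is available from the start.

In dense $C$-minimal structures with exchange, Maalouf constructed a group in the non-trivial linear case \cite{Ma}. Delon and Maalouf \cite{DM} removed linearity, assuming instead definable maximality and a condition on the intervals of the canonical tree. Castle and Hasson \cite{CH} have since treated the linear case in the much larger class of t-minimal structures with the independent neighborhood property. These works produce groups, and leave open the construction of a field.

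We look for the field under a hypothesis which does not mention a tree. Strongly minimal, o-minimal and $C$-minimal theories are all dp-minimal \cite{DGL}. In a dp-minimal theory, an indiscernible sequence of singletons is totally indiscernible or distal \cite{S1}. This separates three situations: the stable one, which contains Hrushovski's examples; the distal one, which contains the o-minimal structures; and the one which is neither, whose model is an algebraically closed valued field. We show that the trichotomy holds in the third. Call a topological structure \emph{nowhere distal} if every non-empty open subset of its home sort contains a non-constant totally indiscernible sequence.

\medskip\noindent
{\bf Theorem 1:} \emph{Let $\U$ be a sufficiently saturated dp-minimal structure, t-minimal with the independent neighborhood property, and nowhere distal. If $\U$ is not topologically $1$-based, then it interprets a commutative ring having an externally definable prime ideal of infinite index. In particular, the Shelah expansion of $\U$ interprets an infinite field.}

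\medskip
Together with \cite{CH}, this gives the trichotomy (Corollary \ref{trichotomy}). It applies to dense $C$-minimal structures with infinite branching, without exchange and without the two additional hypotheses of \cite{DM}. The Shelah expansion is used only to name the prime ideal. Walsberg's examples \cite{W} show that it is a natural place to look for algebraic structure.

The topology turns out to be inessential. A \emph{plane family} on a type is a two-parameter family of generic bijections which behaves like the family of lines $z=s+ux$ (Definition \ref{plane}).

\medskip\noindent
{\bf Theorem 2:} \emph{In an NIP theory, let $p$ be a generically stable type of dp-rank one which carries a plane family. If $p$ is unstable, then the conclusion of Theorem 1 holds.}

\medskip
Baldwin's plane shows that instability cannot be dropped. Theorem 2 also detects non-linearity which is invisible in small neighborhoods, such as that of a truncated valuation ring. We prove nothing about the distal case, which includes finitely branching trees, ordered structures and $p$-adic ones.

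As in \cite{PS} and \cite{DM}, we compare curves passing through a point. Since there is no tree and there are no limits, both have to be replaced. We show that the generically stable extensions of $p$ are the balls of a canonical ultrametric, as they are in valued fields \cite{HL}. Derivatives become homomorphisms between quotients of balls. They form a ring because otherwise a single element would encode both a radius and an independent generic point. This last principle is inspired by Johnson's analysis of $\mathrm{RV}$ in $C$-minimal fields \cite{J1}.

Section \ref{sprel} recalls what we need about generic stability, and Section \ref{sballs} constructs the ultrametric. In Section \ref{splane} we show that instability forces many radii. Derivatives are introduced in Section \ref{sder} and used in Section \ref{sring} to prove Theorem 2. Theorem 1 is deduced in Section \ref{stop}.

\section{Preliminaries}\label{sprel}

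We work in a monster model $\U$ of an NIP theory, with imaginaries. Parameter sets, models and tuples are small, but may be infinite. By a generically stable type \emph{over} $B$ we mean a global generically stable $B$-invariant type $\rho$. We use the following standard facts \cite{S2}.
\begin{itemize}
\item The type $\rho$ is $B$-definable, so it has a canonical base $\Cb(\rho)$. It is finitely satisfiable in every model containing $B$, and it is the only $B$-invariant extension of $\rho|B$.
\item It commutes with every invariant type, and this characterizes generic stability. Hence generic stability passes to definable images $f(\rho)$. It also passes to the type of $(a,b)$, where $a\models\rho$ and $b\models r_a$ for a definable family of generically stable types $r_a$.
\item Its Morley sequences are totally indiscernible. For each formula, an instance which is not in $\rho$ holds of a bounded finite number of their terms. Conversely, the average of a totally indiscernible sequence is generically stable.
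\end{itemize}

\noindent{\bf\emph{Terminology:}} When $\rho$ is understood, $a$ is \emph{generic over $B$} if $a\models\rho|B$. Realizations of generically stable types are \emph{independent} if they realize the product type. This is a symmetric notion. An element $c$ has \emph{rank one} over $B$ if, whenever two sequences are mutually indiscernible over some $B'\supseteq B$, one of them is indiscernible over $B'c$. Elements of $\dcl(Bc)$ then have rank one too. A type over $B$ is \emph{unstable} if some sequence of its realizations is indiscernible, but not totally indiscernible, over a set containing $B$.

\begin{lemma}\label{absorb}
Let $\rho,\sigma$ be generically stable over $B$, let $a\models\rho|B$ and $b\models\sigma|B$ be independent, and let $c$ have rank one over $B$. Then $a\models\rho|Bc$ or $b\models\sigma|Bc$. If $c=f(a,b)$ with $f$ definable over $B$, the first alternative implies $f(a,\sigma)=f(\rho\otimes\sigma)$.
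\end{lemma}
\begin{pf}
Continue $a$ and $b$ to mutually indiscernible Morley sequences whose later terms are generic over $c$. One of them is indiscernible over $Bc$, which gives the dichotomy. In the first case $c$ realizes $f(\rho\otimes\sigma)$ over $Ba$, by symmetry. So the two types in the last assertion agree over $Ba$, and both are $Ba$-invariant.
\end{pf}

The next lemma is the familiar relation between dp-rank and weight, see \cite{OU}.

\begin{lemma}\label{weight}
Let $p$ be generically stable of rank one over a model $M$. Let $a,a'\models p|M$ be dependent, and let $C\supseteq M$. If $a\models p|C$, then $a'\models p|C$.
\end{lemma}
\begin{pf}
Suppose that $\varphi(a',b)$ holds, with $b\in C$ and $\varphi(y,b)\notin p$. Let $J=(b,b_1,b_2,\dots)$, where each $b_n$ realizes a fixed coheir of $\tp(b/M)$ over $Maa'$ and the earlier terms. By commutation, $a\models p|MJ$ and $a'\models p|Mb_1$. Thus $J$ is not indiscernible over $Ma'$. Continue $a$ to a Morley sequence $I$ over $MJ$ whose later terms are generic over $a'$. Then $I$ is not indiscernible over $Ma'$ either, although $I$ and $J$ are mutually indiscernible.
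\end{pf}

\begin{lemma}\label{constant}
Let $\rho$ be generically stable over $B$. An $\mathrm{Aut}(\U/B)$-equivariant map from the realizations of $\rho|B$ to a $B$-invariant linear order is constant.
\end{lemma}
\begin{pf}
Two independent realizations are exchanged by an automorphism, so they have the same image. Any two realizations are independent from a common third.
\end{pf}

\section{Balls: existence and uniqueness}\label{sballs}

Fix a model $M$ and a non-realized generically stable type $p$ of rank one over $M$. Let $P$ be the set of realizations of $p|M$. From now on, all parameter sets contain $M$.

We assume that $p$ carries a \emph{web}. This means an $M$-definable operation $*$ such that, for independent $s,x\in P$, the element $z=s*x$ realizes $p$ over $Ms$ and over $Mx$, and $s=z/x$ and $x=s\backslash z$ for $M$-definable operations $/$ and $\backslash$. These two operations are webs as well.

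\begin{definition}
A \emph{tiling} over $B$ is a $B$-definable family $E=(r_a)_{a\models p|B}$ of generically stable types with the following property: if $a'\models r_a|Ba$, then $a'\models p|B$ and $r_{a'}=r_a$. We call $r_a$ the \emph{tile} at $a$, and $(a,a')$ a \emph{generic pair} of $E$ over $B$.
\end{definition}

A tiling over $B$ is also one over any larger set, and a definable bijection from $p$ to $p$ sends tilings to tilings. Since $a$ and $a'$ have the same type and the same tile,
\[ a\models r_a\,|\,B\,\Cb(r_a)\qquad\text{for every } a\models p|B. \tag{$*$}\]
For tilings over a common set, write $E\le E'$ if the two points of a generic pair of $E$ have the same $E'$-tile. Equivalently, any two generic points with the same $E$-tile have the same $E'$-tile: compare both with a third point, generic in that tile.

\begin{lemma}\label{tile}
Let $\rho$ be a generically stable type over $B$ extending $p|M$. There is a tiling over $B$ whose tile at $s*x$ is $s*\rho$, whenever $s\models p|B$ and $x\models\rho|Bs$.
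\end{lemma}
\begin{pf}
Let $z\models p|B$, and let $x,y$ be independent realizations of $\rho$ over $Bz$. Put $s=z/x$ and $w=s*y$. Then $s$ is generic over $Bxy$. So the type of $(x,z,y,w)=(x,s*x,y,s*y)$ over $B$ is unchanged when $(x,z)$ is exchanged with $(y,w)$. By Lemma \ref{absorb}, one of $x,y$ realizes $\rho$ over $Bzw$, hence both do. Therefore $r_z:=(z/x)*\rho$ does not depend on $x\models\rho|Bz$. The element $w$ realizes $r_z|Bz$ and is generic over $Bxy$. Finally, $r_w=(w/y)*\rho=s*\rho=r_z$.
\end{pf}

\begin{prop}\label{chain}
Any two tilings are comparable. If $E_1\le E_2\le E_1$, they have the same tiles at generic points.
\end{prop}
\begin{pf}
Let $E=(r_a)$ and $E'=(r'_a)$ be tilings over $B$. Take $x,z$ independent and generic over $B$, and put $s=z/x$ and $B'=B\,\Cb(r_x)\,\Cb(r'_z)$. By $(*)$, the pair $(x,z)$ realizes $r_x\otimes r'_z$ over $B'$. We claim that
\[ x\models r_x|B's\iff s*E\le E'. \]
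Let $x'\models r_x|B'sx$. The right side says that the $E'$-tile at $s*x'$ is $r'_z$. This holds if $x'\equiv_{B's}x$. Conversely, if it holds, an automorphism over $Bs$ sending $x$ to $x'$ fixes both $r_x$ and $r'_z$. Hence $x'\equiv_{B's}x$, which proves the claim.

In the same way, $z\models r'_z|B's$ if and only if $E'\le s*E$. By Lemma \ref{absorb}, $s*E$ and $E'$ are therefore comparable. If both inequalities hold, that lemma gives $r'_z/x=z/r_x$, so the tiles of $E'$ are determined by $E$.

Take $E'=s'*E$ with $s'$ generic. Since $s$ and $s'$ can be exchanged, $s*E$ and $s'*E$ are equivalent for the preorder $\le$. The same is true for the web $\backslash$. Now given $E_1$ and $E_2$, put $E=s'\backslash E_1$ and take $s$ generic over everything. Then $s*E$ is equivalent to $s*(s\backslash E_1)=E_1$. Both assertions follow.
\end{pf}

We identify tilings which agree at generic points. By Lemma \ref{constant}, a family $E_t$ of tilings indexed by a generically stable type over $B$ is constant. Its value is a tiling over $B$, whose tile at $a\models p|B$ is that of $E_t$ for any $t$ generic over $Ba$. In particular, the tiling $E^+=s*E$ does not depend on the generic element $s$.

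The tile of $E$ at $a$ is the same for all bases of $E$ over which $a$ is generic. Indeed, given two such bases, take $s$ generic over both and over $a$. Multiplication by $s$ sends either tile to the tile of $E^+$ at $s*a$, a point generic over both bases.

\medskip\noindent
{\bf\emph{Notation:}} The \emph{scale} $\gamma$ of a tiling is the canonical base of the type of its generic pairs. It determines the tiling. If $a\models p|M\gamma$, then $a$ is generic over a conjugate of any base of the tiling, so the tile $r_{\gamma,a}$ is defined. Scales are linearly ordered. The least one, $0$, has realized tiles, and the greatest one, $\infty$, has the single tile $p$.

For arbitrary $a,a'\in P$, write $a\sim_\gamma a'$ if $s*a$ and $s*a'$ have the same tile of scale $\gamma^+$, for $s$ generic over $M\gamma aa'$. These equivalence relations increase with $\gamma$, and $\sim_\gamma$ is type-definable over $M\gamma$. On points generic over $M\gamma$ it means $r_{\gamma,a}=r_{\gamma,a'}$.

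Let $d(a,a')$ be the final segment $\{\gamma:a\sim_\gamma a'\}$. Order final segments by reverse inclusion, and identify $\gamma$ with the segment it generates. Then $d$ satisfies the ultrametric inequality.

\begin{lemma}\label{exact}
If $(a,a')$ is a generic pair of scale $\gamma$ over $M\gamma$, then $d(a,a')=\gamma$.
\end{lemma}
\begin{pf}
Suppose that $a\sim_{\gamma'}a'$ with $\gamma'<\gamma$. Some formula $\varphi(y,y',\gamma')$ implied by $y\sim_{\gamma'}y'$ is not in the global type of generic pairs of scale $\gamma$. Take a Morley sequence of that type over $M\gamma$. Each of its terms is equivalent for some conjugate of $\gamma'$ over $M\gamma$. The largest of the first $n$ conjugates works for the first $n$ terms. For large $n$, this contradicts generic stability.
\end{pf}

\begin{lemma}\label{orth}
Let $\pi$ be generically stable over $N$, and $\bar y\models\pi|N$.
\begin{enumerate}
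\item Suppose that $N$ is a model, $a\in P\cap N$, $a'\in P$, and $d(a,a')$ is not fixed by $\mathrm{Aut}(\U/N)$. Then $\bar y\models\pi|Na'$.
\item For every scale $\gamma$, we have $\bar y\models\pi|N\gamma$.
\end{enumerate}
\end{lemma}
\begin{pf}
\emph{1.} Let $(a'_j,\bar y_j)_{j\in\mathbb Z}$ be a Morley sequence of a coheir of $\tp(a'\bar y/N)$, with $(a'_0,\bar y_0)=(a',\bar y)$. Any two conjugates of $a'$ can be followed by a common realization of this coheir. So if the distances $d(a,a'_j)$ were equal, $d(a,a')$ would be fixed. They are thus strictly monotone, and $J=(a'_j)_{j\ne0}$ is not indiscernible over $Na'$.

The tuple $\bar y$ is generic over $NJ$: use uniqueness of invariant extensions for $j<0$, and commutation for $j>0$. Continue $\bar y$ to a Morley sequence over $NJ$ whose later terms are generic over $a'$. It is mutually indiscernible with $J$, so it is indiscernible over $Na'$.

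\emph{2.} Take $a\models p|N\gamma\bar y$ and a model $N'\supseteq Na$ over which $\bar y$ is generic. If $\gamma\in\dcl(N')$ we are done. Otherwise let $a'\models r_{\gamma,a}|M\gamma a$. By Lemma \ref{exact}, $d(a,a')=\gamma$, so $\gamma\in\dcl(N'a')$. Now apply \emph{1}.
\end{pf}

Thus adding scales to the parameters never affects genericity, and we shall do so without comment. In particular, $r_{\gamma,a}$ is defined for every $a\in P$. We call the $\sim_\gamma$-class of $a$ a \emph{ball of radius $\gamma$}, and $r_{\gamma,a}$ its \emph{generic type}. Two points are \emph{close} if they lie in a ball of radius $<\infty$.

\begin{prop}\label{balls}
\begin{enumerate}
\item Let $\rho$ be generically stable over $B$ and extend $p|M$. Then $\rho$ is the generic type of a ball. The realizations of $\rho|B$ lie in this ball, and the distance between two independent ones is its radius.
\item If $a\models p|C$ and $a'$ is close to $a$, then $a'\models p|C$.
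\end{enumerate}
\end{prop}
\begin{pf}
\emph{1.} Choose $\gamma$ such that $\gamma^+$ is the scale of the tiling given by Lemma \ref{tile}. For $a\models\rho|B$ and $s$ generic, $s*\rho$ and $s*r_{\gamma,a}$ are both its tile at $s*a$. So $\rho=r_{\gamma,a}$, and Lemma \ref{exact} gives the rest.

\emph{2.} By Lemmas \ref{exact} and \ref{orth}, independent points are at distance $\infty$. So close points are dependent, and Lemma \ref{weight} applies.
\end{pf}

By the second part, an independent tuple stays independent when we replace some of its points by close ones.

\begin{lemma}\label{maps}
Let $f$ be a $C$-definable function from the realizations of $p|C$ to $P$. For each $\gamma$ there is a scale $f(\gamma)$ such that
\[ f(r_{\gamma,a})=r_{f(\gamma),f(a)}\qquad\text{for all } a\models p|C. \]
Hence $a\sim_\gamma a'$ implies $f(a)\sim_{f(\gamma)}f(a')$ for such points. If $\gamma'<\gamma$ and $f(\gamma)\ne0$, then $f(\gamma')<f(\gamma)$. If $f$ depends on a parameter realizing a generically stable type, $f(\gamma)$ does not depend on that parameter.
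\end{lemma}
\begin{pf}
Put $C'=C\gamma\,\Cb(r_{\gamma,a})$. By $(*)$, $f(a)$ realizes $f(r_{\gamma,a})$ over $C'$, so it lies in the corresponding ball. By Lemma \ref{constant}, the radius depends neither on $a$ nor on the parameter.

Clearly $f(\gamma')\le f(\gamma)$. Suppose that $f(\gamma')=f(\gamma)\ne0$, and let $a'\models r_{\gamma',a}|C'\gamma'a$. Then $a$ and $f(a')$ are independent realizations of $r_{\gamma,a}$ and $f(r_{\gamma,a})$ over $C'\gamma'$. Neither is generic over $a'$, contradicting Lemma \ref{absorb}.
\end{pf}

We call a definable bijection $f$ from $p$ to $p$ an \emph{isometry} if $f(\gamma)=\gamma$ for all $\gamma$.

\section{Plane families of functions}\label{splane}

\begin{definition}\label{plane}
Let $p,q$ be non-realized generically stable types of rank one over $M$. A \emph{plane family} on $p$ is an $M$-definable function $F$ such that, for $(s,u,x)\models p\otimes q\otimes p$ and $z=F(s,u,x)$, the following hold.
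\begin{itemize}
\item[(P1)] The element $z$ realizes $p$ over $Mus$ and over $Mux$. Moreover $x\in\dcl(Musz)$, and $s=S(u,x,z)$ for an $M$-definable function $S$.
\item[(P2)] If $v\models q|Msux$ and $s'=S(v,x,z)$, then $x\in\acl(Msus'v)$.
\end{itemize}
\end{definition}

Thus (P2) says that two generic curves through a point meet there in an algebraic point. Until the end of Section \ref{sring}, we fix a plane family $F$ on an unstable $p$.

Add a generic $u^*$ to $M$. Then $s*x=F(s,u^*,x)$ is a web, and Section \ref{sballs} applies. By Lemma \ref{maps}, the generic maps $F(\cdot,u,x)$ all act in the same way on scales, and so do the maps $F(s,u,\cdot)$. Precompose $F$, in $s$ and in $x$, with the inverse of one fixed map of each kind, and enlarge $M$. We may then assume that \emph{all these maps are isometries}, and we redefine $*$ from the new $F$ and a new $u^*$.

The maps $x\mapsto z/x$ and $s\mapsto s\backslash z$ are isometries too. Indeed, if $s*x=s'*x'$ with $x'$ close to $x$, then $d(s,s')=d(s*x,s'*x)=d(x,x')$. Enlarging $M$ preserves instability, since we can multiply a witnessing sequence by a generic element.

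\medskip\noindent
{\bf\emph{Notation:}} For $t=(s,u,v)\models p\otimes q\otimes q$, put
\[ \sigma_t(x)=S(v,x,F(s,u,x)). \]
So $F(\sigma_t(x),v,\cdot)$ is the curve with parameter $v$ which meets $F(s,u,\cdot)$ at $x$. By (P2), $x\in\acl(Mt\,\sigma_t(x))$ whenever $x$ is generic over $t$.

\begin{lemma}\label{pairs}
For $x,x'\in P$ there is a scale $\delta(x,x')$ such that, for all $B\ni x,x'$ and $t$ generic over $B$, the pair $(\sigma_t(x),\sigma_t(x'))$ is a generic pair of that scale over $B$.
\end{lemma}
\begin{pf}
Put $z=F(s,u,x)$ and $c_w=F(S(w,x,z),w,\cdot)$. The tuple $(z,u,v)$ is generic over $B$. So $c_u(x')$ and $c_v(x')$ are independent realizations over $Bz$ of the generic type of a ball. Its radius $\delta(x,x')$ does not depend on $z$. The isometry $S(v,x',\cdot)$ sends $c_v(x')$ to $\sigma_t(x)$, which is generic over $B$. It sends $c_u(x')$ to $\sigma_t(x')$, which is therefore generic over $Bzv$ in the ball of that radius around $\sigma_t(x)$.
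\end{pf}

\begin{prop}\label{many}
For every model $N$, some scale does not belong to $\dcl(N)$.
\end{prop}
\begin{pf}
Suppose not. Enlarging $N$, take a sequence $(x_l)_{l\in\mathbb Q}$ in $P$ which is indiscernible, but not totally indiscernible, over $N$. Then $\delta=\delta(x_j,x_k)$ is the same for all $j<k$. By (P2), $\delta\ne0$.

Let $t,t'$ be independent and generic over $N$ and the sequence. Let $I$, $J$ and $K$ be the subsequences indexed by $(-1,0)$, $(0,1)$ and $(-2,-1]\cup[1,\infty)$. Then $I$ and $J$ are mutually indiscernible over $B=Ntt'x_{-2}K$. Take $x_i\in I$, $x_j\in J$, and put
\[ w=\sigma_t(x_i)*\sigma_{t'}(x_j). \]
One of $I,J$ is indiscernible over $Bw$. The cases are symmetric, so suppose that $J$ is. For $x_k\in J$ with $k>j$, we get
\[ \sigma_t(x_i)=w/\sigma_{t'}(x_j)\equiv_B w/\sigma_{t'}(x_k). \]

Let $\beta$ be the ball of radius $\delta$ containing all the $\sigma_t(x_l)$. It is defined over $Ntx_{-2}$. By Lemma \ref{pairs}, and since $y\mapsto w/y$ is an isometry, $w/\sigma_{t'}(x_k)$ is generic in $\beta$ over $Nt$ and the whole sequence. Hence $\sigma_t(x_i)$ is generic in $\beta$ over $Ntx_{-2}K$.

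Continue $\sigma_t(x_i)$ to a Morley sequence over this set, with later terms generic over $x_i$. It is mutually indiscernible with $K$ over $Ntx_{-2}$, and it does not remain indiscernible over $x_i$. So $K$ is indiscernible over $Nx_i$. But then $x_i$ can be moved to any position in a tuple from $K$ without changing its type. This makes the original sequence totally indiscernible, a contradiction.
\end{pf}

\section{Translations and derivatives}\label{sder}

{\bf\emph{Notation:}} Put $L_t(a)=t*a$ and $R_t(a)=a*t$. Given $o\in P$, a point $a$ independent from $o$, and $h$ close to $o$, put $a+h=(a/o)*h$. The map $h\mapsto a+h$ is an isometry sending $o$ to $a$. We write $b\mapsto b-a$ for its inverse. ``For all large $\delta'<\delta$'' means for all $\delta'$ in a non-empty interval $[\delta_0,\delta)$.

\begin{prop}\label{translations}
Let $0<\delta\le\gamma<\infty$. For all large $\delta'<\delta$, and every ball $Z$ of radius $\gamma$, there is an abelian group $A$ acting freely on $Z/{\sim_{\delta'}}$, whose orbits are the balls of radius $\delta$. It contains the permutation induced by $g_{t'}g_t^{-1}$ whenever $g_t$ is $L_t$, $R_t$ or $F(t,u,\cdot)$, the tuple $(t,u)$ is generic over a point of $Z$, and $t'\sim_\delta t$.
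\end{prop}
\begin{pf}
Consider $k_\tau=L_s^{-1}g_t$, where $\tau=(s,t)$ and $(s,t,u,a)$ is independent. Let $\tau'\sim_\delta\tau$ coordinatewise, and let $a'\sim_\gamma a$. We claim that, for all large $\delta'<\delta$,
\[ k_\tau(a)\sim_{\delta'}k_{\tau'}(a)\iff k_\tau(a')\sim_{\delta'}k_{\tau'}(a'). \tag{1}\]
Take $\tau''$ generic, over everything so far, in the product of the two balls of radius $\delta$ around $\tau$. Then take $o$ generic. The function $f(y)=k_\tau(y)-k_{\tau''}(y)$ has its values in a ball of radius $\delta$, so $f(\infty)\le\delta$. By Lemma \ref{maps}, $\delta_0=f(\gamma)$ is less than $\delta$ and does not depend on the choices. The points $a,a'$ are generic over $u\tau\tau''o$, so $f(a)\sim_{\delta_0}f(a')$. The same holds with $\tau'$ in place of $\tau$. Since $y\mapsto y-k_{\tau''}(a)$ and $y\mapsto y-k_{\tau''}(a')$ are isometries, (1) follows for $\delta'\ge\delta_0$.

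Fix $z\in Z$. For $s$ generic over $z$, let $A_s$ be the set of permutations of $Z/{\sim_{\delta'}}$ induced by the maps $L_{s'}L_s^{-1}$ with $s'\sim_\delta s$. If $a\sim_\delta b$ in $Z$, exactly one of them sends the class of $a$ to that of $b$.

Given $g_{t'}g_t^{-1}$, take $s$ generic over $tuz$ and choose $s'$ so that $L_{s'}L_s^{-1}$ agrees with it at $z$. By (1), the two maps agree on $Z$ modulo $\sim_{\delta'}$. Taking $g=L$, we see that $A=A_s$ does not depend on $s$. It is a group, since $A_s=A_{s'}$ and $(L_{s''}L_{s'}^{-1})(L_{s'}L_s^{-1})=L_{s''}L_s^{-1}$.

Finally, write $z=s*x$. Any two elements of $A$ are induced by maps $L_{s'}L_s^{-1}$ and $R_{x'}R_x^{-1}$. Both of their products send $z$ to $s'*x'$, so they commute.
\end{pf}

For $a\sim_\delta b$ in $Z$, let $[a,b]\in A$ be the element sending the class of $a$ to that of $b$. Call it \emph{small} if $d(a,b)<\delta$. This does not depend on $a$, and the small elements form a subgroup.

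Through $b\mapsto[z,b]$, the group $A$ is the set of balls of radius $\delta'$ inside a ball of radius $\delta$. Coding these balls by canonical bases makes $A$ a pro-definable group, whose elements have rank one. The image of $r_{\delta,z}$ is its \emph{generic type}. This type is invariant under translations, hence also under negation. Every element is a difference of two elements which are generic over any prescribed set. If $o$ is generic and $h\sim_\delta o$, then $a\mapsto a+h$ is $R_hR_o^{-1}$. So $[a,a+h]$ does not depend on $a\in Z$.

\medskip\noindent
{\bf\emph{Notation:}} We now fix the following data.
\begin{itemize}
\item Independent points $x,z\in P$, and a model $N_0$ containing them.
\item Independent realizations $u_0,u_1$ of $q|N_0$, and a model $N\supseteq N_0u_0u_1$.
\item A scale $\gamma\notin\dcl(N)$, given by Proposition \ref{many}. Note that $0<\gamma<\infty$.
\end{itemize}
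Let $X$ and $Z$ be the balls of radius $\gamma$ around $x$ and $z$. Let $c_v=F(S(v,x,z),v,\cdot)$ be the curve through $(x,z)$ with parameter $v$.

For $v\models q|N_0u_0$, put $\sigma=\sigma_t$ with $t=(S(u_0,x,z),u_0,v)$. The point $x$ is generic over $t$. The scale $\delta=\sigma(\gamma)$ does not depend on $v$, and it is non-zero by (P2). For $y\in X$ we have
\[ d(\sigma x,\sigma y)=d(c_v(y),c_{u_0}(y))\le\gamma, \]
so $\delta\le\gamma$.

Let $A_X$ be a group given by Proposition \ref{translations} for $X$, with $\gamma$ in the role of $\delta$ and some fixed precision $\gamma'<\gamma$. Let $A$ be the group for $Z$, $\delta$ and $\delta'$. Define the \emph{derivative}
\[ D_v(y)=[c_v(y),c_{u_0}(y)]\in A\qquad(y\in X). \]

\begin{prop}\label{derivative}
For all large $\delta'<\delta$, the following hold for all $v\models q|N_0u_0$.
\begin{enumerate}
\item The map $[x,y]\mapsto D_v(y)$ is a homomorphism from $A_X$ onto $A$, and sends the generic type to the generic type.
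\item Its kernel does not depend on $v$.
\item If $D_v(y)$ is not small, then $w\mapsto D_w(y)$ sends $q$ to the generic type of $A$.
\end{enumerate}
\end{prop}
\begin{pf}
\emph{1.} For $y\in X$ put $c^y=F(\sigma y,v,\cdot)$. Thus $c^x=c_v$ and $c^y(y)=c_{u_0}(y)$. By Proposition \ref{translations}, $c^y(c^x)^{-1}$ induces an element of $A$. Hence
\[ D_v(y)=[c^x(y'),c^y(y')]\qquad\text{for all } y'\in X. \tag{2}\]
In particular, $D_v(y_1)=D_v(y_2)$ if and only if $\sigma y_1\sim_{\delta'}\sigma y_2$. Since $\sigma(\gamma')<\delta$, the map is well defined on $A_X$ for all large $\delta'$. Taking $y'=x$ in (2) shows that it sends the generic type to the generic type.

Take $o$ generic, and then $h$ generic in the ball of radius $\gamma$ around $o$. Every $y\in X$ is generic over $toh$. The function
\[ f(y)=c_{u_0}(y+h)-c^y(y+h) \]
is defined over $Mtoh$ and has its values in a ball of radius $\delta$. By Lemma \ref{maps}, $f(\gamma)<\delta$, and this scale does not depend on the choices. For $\delta'\ge f(\gamma)$ and $y\in X$, we obtain $[c^y(y+h),c_{u_0}(y+h)]=D_v(x+h)$. Together with (2), this gives
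\[ D_v(y+h)=D_v(y)+D_v(x+h). \]
The elements $[x,x+h]$ are the generic elements of $A_X$, and they generate it. So the map is a homomorphism. Its image contains all generic elements, so it is onto.

\emph{2.} As $\gamma\notin\dcl(N)$, it has a conjugate $\gamma_1<\gamma$ over $N$. Take $\delta'\ge\sigma(\gamma_1)$. If $y\sim_{\gamma_1}x$, then $D_v(y)=0$ for every $v$. Otherwise $\gamma_1<d(x,y)\le\gamma$, so $d(x,y)$ is not fixed by $\mathrm{Aut}(\U/N_0)$. By Lemma \ref{orth}, $(u_0,v)$ is generic over $N_0y\delta'$. So whether $c_v(y)\sim_{\delta'}c_{u_0}(y)$ does not depend on $v$.

\emph{3.} We are in the second case above. So $c_{u_0}(y)$ and $c_v(y)$ are independent realizations of the image of $q$ under $w\mapsto c_w(y)$. Their distance is $\delta$. By Proposition \ref{balls}, that image is the generic type of a ball of radius $\delta$.
\end{pf}

We can therefore define automorphisms $\hat v$ of $A$ by
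\[ \hat v\,(D_{u_1}(y))=D_v(y). \]
They preserve the generic type. For each $b\in A$ which is not small, $v\mapsto\hat vb$ sends $q$ to the generic type.

\section{The ring law}\label{sring}

Let $B$ consist of $N$ and the finitely many scales in use. We first show that the quotient of $A$ by the small elements behaves like a minimal group.

\begin{lemma}\label{minimal}
Let $(b_i)$ be a sequence in $A$, indiscernible over $C\supseteq B$. If $b_0$ is not generic over $C$, then $b_0-b_1$ is small.
\end{lemma}
\begin{pf}
We may index the sequence by $\mathbb Q$. Suppose that its differences are not small. Take $v,v'$ independent and generic over $C$ and the sequence. For some $i<0<j$, put $c=\hat vb_i+\hat v'b_j$. The two halves of the sequence are mutually indiscernible over $Cvv'$, so one of them remains indiscernible over $c$. By symmetry, suppose it is the right half. Then for $k>j$,
\[ b_i\equiv_C\hat v^{-1}(c-\hat v'b_k)=b_i+\hat v^{-1}\hat v'(b_j-b_k). \]
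The right side is generic over $C$, since $v'$ is generic over the other parameters. So $b_i$ is generic over $C$.
\end{pf}

\begin{prop}\label{closure}
For all large $\delta'<\delta$, the following holds. If $u,v\models q|B$ are independent and $e$ is $\hat u+\hat v$ or $\hat u\hat v$, then $e=\hat w$ for some $w\models q|Bu$.
\end{prop}
\begin{pf}
Start with any $\delta'$ as in Proposition \ref{derivative}. Let $y$ be generic in $X$ over $Buv$, and put $b=D_{u_1}(y)$. As $v$ is generic over $Buy$, so is $eb$. Hence there is $w\models q|Buy$ with $\hat wb=eb$.

The element $w$ is not generic over $Nuv$. Otherwise, since $d(x,y)=\gamma\notin\dcl(N)$, Lemma \ref{orth} would make $(u,v,w)$ generic over $By$. Then $\hat wb$ would be generic over $Buvy$, although it equals $eb$.

Take a sequence $(y_n,w_n)$ of realizations of $\tp(yw/Buv)$, indiscernible over $Buv$, with each $y_n$ generic over $Buv$ and the earlier terms. Let $y^*$ be generic in $X$ over all this, and put $b^*=D_{u_1}(y^*)$. The element $\hat w_nb^*$ is generic over $By^*$, but not over $By^*uv$. Indeed, if it were, then $(u,v)$ and $\hat w_nb^*$ would be independent over $By^*$. Neither is generic over $w_n$, which contradicts Lemma \ref{absorb}.

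By Lemma \ref{minimal}, $(\hat w_0-\hat w_1)b^*$ is small. Suppose that a pro-definable endomorphism sends one generic element to an element $[z,z']$ with $z\sim_{\delta''}z'$, where $\delta'\le\delta''<\delta$. Then it does so for all generic elements, with the same $\delta''$, by Lemma \ref{orth}. Hence it does so for all elements. Thus $\hat w_0-\hat w_1$ has small values.

Now $b_1=D_{u_1}(y_1)$ is generic over $Buvw_0$, and $(e-\hat w_0)b_1=(\hat w_1-\hat w_0)b_1$ is small. By the same remark, $e$ and $\hat w_0$ become equal when $\delta'$ is replaced by a large enough $\delta''<\delta$. The pair $(u,v)$ is generic over $B\delta''$, so the same $\delta''$ works for all independent pairs.
\end{pf}

Fix such a $\delta'$. An endomorphism of $A$ is determined by its germ on the generic type. This type is definable, so $\hat v$ is coded by a tuple of imaginaries depending definably on $v$. Let $\hat q$ be the image of $q$ under $v\mapsto\hat v$. It is generically stable and non-realized. By Proposition \ref{closure} and uniqueness of invariant extensions,
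\[ \hat u+\hat q=\hat q\quad\text{and}\quad\hat u\,\hat q=\hat q\qquad\text{for all } u\models q|B. \]

Let $R$ be the additive group generated by these $\hat u$. By the first identity, $\hat q$ is invariant under translation by $R$. So each element of $R$ is a difference of two realizations of $\hat q$, each generic over any prescribed set. By the second identity, $\hat uR=R$. Thus $R$ is closed under composition. Since $\hat u$ is a bijection, $R$ contains $1$ and $\hat u^{-1}$. So $R$ is a pro-definable ring whose generic elements are units.

It remains to pass to a definable ring. The additive part of the next proof is the usual argument for groups with a definable generic type, as in \cite{HR}.

\begin{lemma}\label{envelope}
Some non-zero quotient $R_1$ of $R$ is a type-definable subring of an interpretable ring.
\end{lemma}
\begin{pf}
Choose a definable function $f$ on $R$ which is not constant on $\hat q$. The set $J$ of $r\in R$ such that $f(g+r)=f(g)$ for generic $g$ is a proper, relatively definable additive subgroup. The ideal $I=\{r:RrR\subseteq J\}$ is relatively definable too, since it suffices to test $grg'\in J$ for independent generic $g,g'$. Elements of $R$ are represented by pairs of realizations of $q$. So $R_1=R/I$ is type-definable in an imaginary sort, and its operations are relatively definable. It inherits a translation-invariant definable generic type.

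By compactness, take definable symmetric sets $X_0\supseteq X_1\supseteq X_2\supseteq R_1$ with $X_{i+1}+X_{i+1}\subseteq X_i$, such that the abelian group identities hold for elements of $X_0$. Let $Y$ be the definable set of $y\in X_0$ such that $y+g\in X_2$ for generic $g\in R_1$. Then $R_1\subseteq Y\subseteq X_1$ and $Y+R_1=Y$. So $G=\{y\in Y:y+Y=Y\}$ is a definable group between $R_1$ and $X_1$.

Taking $X_0$ small enough, we may assume that the ring identities hold for elements of $G$, although products may leave $G$. The subgroup $L=\{y\in G:R_1y\subseteq G\}$ is definable, since it suffices to test $gy\in G$ for generic $g$. It contains $R_1$, and $R_1L\subseteq L$. Then $\{y\in L:yL\subseteq L\}$ is a definable ring containing $R_1$.
\end{pf}

\begin{theorem}\label{main}
If a generically stable unstable type of rank one carries a plane family, then $\U$ interprets a commutative ring with an externally definable prime ideal of infinite index. Hence the Shelah expansion of $\U$ interprets an infinite field.
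\end{theorem}
\begin{pf}
We first show that some $a\in R_1$ generates an infinite subring. Otherwise, by compactness, $R_1$ satisfies an identity $y^m=y^n$ with $m<n$. Let $V$ be a simple $R_1$-module and $D$ its division ring of endomorphisms. By the density theorem, the identity holds in the ring of $k\times k$ matrices over $D$ (or its opposite), for every finite $k\le\dim_DV$. Considering nilpotent matrices gives $\dim_DV\le m$. By Jacobson's commutativity theorem $D$ is a field, so it is finite. Thus $V$ is finite. But the differences of a generic Morley sequence are units, so its terms send a non-zero vector to distinct vectors. This is a contradiction.

Let $\Lambda$ be the center of the centralizer of $a$ in the ring given by Lemma \ref{envelope}. It is an interpretable commutative ring containing $\mathbb Z[a]$. Being infinite and finitely generated, $\mathbb Z[a]$ has a minimal prime of infinite index. Some prime $\mathfrak p$ of $\Lambda$ lies over it, so $\Lambda/\mathfrak p$ is an infinite domain.

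Prime ideals are externally definable, as observed in \cite{J2}. Indeed, by compactness, in an elementary extension there is an element divisible by every member of $\Lambda\setminus\mathfrak p$ and by no member of $\mathfrak p$. The required field is the fraction field of $\Lambda/\mathfrak p$.
\end{pf}

\section{Topological structures}\label{stop}

Recall that $\U$ is \emph{t-minimal} if it has a Hausdorff topology with a definable basis, in which a definable subset of the home sort is infinite exactly when it has non-empty interior. Call a tuple \emph{general} over $A$ if none of its coordinates is algebraic over $A$ and the others. A \emph{box} is a product of non-empty definable open sets. Assume the independent neighborhood property of \cite{CH}. We use the following facts from that paper.
\begin{itemize}
\item[(F1)] Every box contains general points. An $A$-definable set containing a general point over $A$ is a neighborhood of it.
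\item[(F2)] Every neighborhood of a general point contains one which is defined over parameters keeping the point general.
\item[(F3)] Near any tuple, the realizations of its type form the graph of a continuous definable function of a general subtuple. Interalgebraic general tuples correspond under a definable local homeomorphism.
\item[(F4)] The structure is topologically $1$-based if and only if, for all tuples $a,b$, any two fibers of the infinitesimal neighborhood of $(a,b)$ in its type, under projection to the second component, are equal or disjoint \cite[Theorem 2]{CH}.
\end{itemize}
By (F2) and (F1), a definable property which holds on some neighborhood of a general point holds on a fixed neighborhood for all nearby values of the point.

Call $F(t,x)$ \emph{rectangular} on a box if, on that box, $F(t,x)=F(t',x)$ implies $F(t,x')=F(t',x')$.

\begin{lemma}\label{topfamily}
Suppose that $\U$ is not topologically $1$-based. There is a continuous definable function $z=F(s,u,x)$ on a box of $\U^3$ with the following properties.
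\begin{enumerate}
\item The maps $(s,u,x)\mapsto(u,x,z)$ and $(s,u,x)\mapsto(s,u,z)$ are homeomorphisms onto open sets.
\item For fixed $(x,z)$, the map sending $u$ to the germ at $x$ of the curve with parameter $u$ through $(x,z)$ has finite fibers.
\end{enumerate}
\end{lemma}
\begin{pf}
Suppose that every definable $F(t,x)$, with $x$ a single variable, is rectangular near every general point. Changing one coordinate at a time, the same holds when $x$ is a tuple. By (F3), the type of any $(a,b)$ is locally given by $a=(a_0,\alpha(a_0,b_0))$ and $b=(b_0,\beta(a_0,b_0))$. If $(a,b)$, $(a,b')$ and $(a',b)$ lie on this graph near the given point, rectangularity of $\alpha$ and $\beta$ puts $(a',b')$ on it too. By (F4), $\U$ is then topologically $1$-based.

So some $F(t,x)$ is not rectangular near a general point. By (F1), it is rectangular on no box in some neighborhood of that point. For each variable, either $F$ is locally independent of it, or it is algebraic over the value of $F$ and the other variables. In the second case, (F3) allows us to exchange it locally with the value. The second case occurs for $x$ and for some coordinate $s$ of $t$, since $F$ is not rectangular. Write $t=(s,u_1,\dots,u_m)$.

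Consider the germ at $x$ of the curve with parameters $u_i$ through $(x,z)$. Suppose that it is locally constant in each $u_i$ at our general point. Then it does not depend on $u=(u_i)$ on a box. At a general point $(u,u',x,z)$ with $u,u'$ in that box, the two curves agree on a neighborhood of $x$, uniformly for nearby points. Comparing with $u'$, two nearby curves which meet there agree on a fixed neighborhood. So $F$ is rectangular on a box, a contradiction.

Thus, for some $i$, the germ is not locally constant in $u_i$. By (F1) this persists on a box. There its fibers in $u_i$ have empty interior, so they are finite. Fix the other $u_j$.
\end{pf}

We still need generically stable types of matching sizes. Say that a type is \emph{infinitesimal over $B$} if it concentrates on every $B$-definable neighborhood of some tuple of $B$.

\begin{lemma}\label{inf}
Let $\U$ be dp-minimal, and let $f(y,\bar c,\bar e)$ be a continuous function on a box, with values in the home sort, injective in $y$, and defined over a model $B$. Let $\pi$ and $\tau$ be generically stable over $B$, with $\pi$ non-realized. Let $\rho$ be generically stable and infinitesimal over $B$ at a point of the box for $\bar c$. Then, for $\bar e$ generic in $\tau$, the type $f(\pi,\bar c,\bar e)$ does not depend on the generic realization $\bar c$ of $\rho$.
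\end{lemma}
\begin{pf}
Otherwise Lemma \ref{absorb} gives $f(y,\rho,\bar e)=f(y',\rho,\bar e)$ for independent generic $y,y'$. Consider the condition that some basic open set belongs to the first type and not to the second. It is a definable condition on $(y,y',\bar e)$. By continuity, it holds for all $y\ne y'$ and $\bar e$ in $B$ which lie in the box. By finite satisfiability it holds for the generic tuple, a contradiction.
\end{pf}

\begin{prop}\label{reduction}
Under the hypotheses of Theorem 1, some unstable generically stable type of rank one carries a plane family.
\end{prop}
\begin{pf}
Take $F$ from Lemma \ref{topfamily}, with local inverse $s=S(u,x,z)$, and work near a point $(s^0,u^0,x^0,z^0)$ of its graph. Every non-empty open set carries a non-realized generically stable type. Choose such types successively:
\begin{itemize}
\item a type $\pi$ near $z^0$, and a model $M_0$ over which all these data are defined;
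\item a type $p$ infinitesimal at $x^0$ over $M_0$, defined over a model $M_1\supseteq M_0$;
\item a type $q$ infinitesimal at $u^0$ over $M_1$, defined over a model $M_2\supseteq M_1$.
\end{itemize}
Let $(u,x,y,z^*)$ realize $q\otimes p\otimes p\otimes\pi$ over $M_2$. Put $s=S(u,y,z^*)$ and $w=F(s,u,x)$.

By Lemma \ref{inf} over $M_0$, the type $S(u,y,\pi)$ does not depend on $(u,y)$. So $s$ is independent from $(u,x,y)$ over $M_2$. As in Lemma \ref{tile}, the type of $(y,z^*,x,w)$ over $M_2u$ is therefore symmetric in the two pairs. By Lemma \ref{absorb}, $w$ is independent from each of $x$ and $y$ over $M_2uz^*$.

By Lemma \ref{inf} over $M_1$, the type $p'=S(u,p,z^*)$ does not depend on $u$. Likewise $p''=F(S(u,y,z^*),u,p)$ does not depend on $u$. It does not depend on $y$ either, by the previous paragraph. So, over a model $M\supseteq M_2z^*$, the function $F$ sends $p'\otimes q\otimes p$ to $p''$, and its value is generic over $(u,s)$ and over $(u,x)$. Fixed generic partial maps of $F$ identify $p'$ and $p''$ with $p$. After enlarging $M$, this gives (P1).

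Two independent realizations of $q$ give distinct germs at $x$. So $x$ is a non-interior point of the set where the two curves agree. A definable set has only finitely many non-interior points, which gives (P2).

Finally, the realizations of $p|M$ form an open set. In it, choose decreasing basic open sets $O_n$ and points $a_n\in O_n\setminus O_{n+1}$. Extracting an indiscernible sequence of pairs, we get one whose points are cut into two infinite parts by a formula. By NIP, the sequence of points is not totally indiscernible. So $p$ is unstable.
\end{pf}

Theorem 2 is Theorem \ref{main}, and Proposition \ref{reduction} deduces Theorem 1 from it. The main theorem of \cite{CH} supplies the linear case of the following statement.

\begin{corollary}\label{trichotomy}
Let $\U$ be sufficiently saturated, dp-minimal, t-minimal with the independent neighborhood property, and nowhere distal. Then one of the following holds.
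\begin{enumerate}
\item It is trivial, in the sense of \cite{CH}.
\item It is topologically $1$-based, and some open subset is a type-definable locally linear abelian group.
\item Its Shelah expansion interprets an infinite field.
\end{enumerate}
\end{corollary}

\begin{corollary}
Let $\U$ be a sufficiently saturated dense $C$-minimal structure in which every cone contains a node with infinite branching. If $\U$ is not topologically $1$-based, then its Shelah expansion interprets an infinite field.
\end{corollary}
\begin{pf}
Such a structure is dp-minimal \cite{DGL}, and t-minimal with the independent neighborhood property \cite{CH}. By $C$-minimality, the generic type of a node with infinite branching is definable and finitely satisfiable in a small model. So it is generically stable, and $\U$ is nowhere distal.
\end{pf}

\end{document}
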